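\documentclass[11pt]{scrartcl}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Tetrahedral meshes in polyhedral domains: the maximum angle
condition with polynomially many elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{footnotesize}
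\noindent{\bf Abstract.} This paper deals with the number of tetrahedra
needed to mesh a polyhedron without large angles. It is shown that every
polyhedron, and every polyhedral complex in $\R^3$, of combinatorial size
$n$ has a conforming tetrahedral mesh with $n^{O(1)}$ elements in which
all face angles and all dihedral angles are bounded by an absolute
constant less than $\pi$. Neither bound depends on the angles, the aspect
ratios or the feature sizes of the input. Results of this type were known
in the plane and for finite point sets. The mesh is anisotropic. It is
built from aligned slices in model domains and is then moved into place
by nodal interpolation of Lipschitz maps. As a consequence, any
tetrahedral mesh, however degenerate, has a refinement of polynomial size
that satisfies the maximum angle condition with an absolute constant.
\end{footnotesize}

\section{Introduction}

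Let $\Omega\subset\R^3$ be a bounded polyhedron with $n$ vertices, edges
and faces in total. For a tetrahedron $T$ let $\alpha(T)$ be the largest
of its face angles and dihedral angles. Our goal is a conforming
tetrahedral mesh $\cT$ of $\Omega$ with
\begin{equation}\label{eq:aim1}
  \alpha(T)\le\alpha_0<\pi\qquad\text{for all }T\in\cT
\end{equation}
and
\begin{equation}\label{eq:aim2}
  \#\cT\le Cn^C,
\end{equation}
where $\alpha_0$ and $C$ are absolute constants. Interior faces, edges
and points may be prescribed as well.

Inequality \eqref{eq:aim1} is the maximum angle condition of Babu\v ska
and Aziz \cite{BA}, Jamet \cite{Jamet} and K\v r\'i\v zek \cite{Krizek},
the usual hypothesis in the analysis of anisotropic finite elements. It
is not necessary for convergence, but meshes that violate it can lock,
see \cite{Kucera,Slivers}. If small angles were excluded too, then
\eqref{eq:aim2} would fail already for a thin box. For polygons and for
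planar straight line graphs, \eqref{eq:aim1} and \eqref{eq:aim2} can be
achieved together \cite{BMR,Mitchell,Tan}. The three-dimensional case
has remained open. We know of no earlier bound on $\#\cT$ in terms of
$n$ alone, polynomial or not, for any fixed $\alpha_0<\pi$.

If some direction is uniformly transversal to all faces, the problem can
be projected into the plane. The difficulty is that for $n$ faces the
best angle of transversality may be of order $1/n$. Localization does
not help, since many nearly parallel edges may run at arbitrarily small
mutual distances and carry faces in all directions. Such a bundle has to
be filled with needles, and thin layers between faces have to be filled
with flat elements. Both kinds of elements pass any refinement on to
their neighbours, and this propagation has to be stopped.

Two of our tools have counterparts in the interpolation theory of
Apel, Lombardi and Winkler \cite{ALW} for the meshes of Apel and Nicaise
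\cite{AN}. These meshes are sliced by non-parallel planes, and edges in
neighbouring planes have the same projection along a distinguished
direction. Each element then has one edge in that direction and two
edges in the planes. The gradient of an interpolant is estimated along
these three edges separately, so that neither orthogonality nor an
inverse inequality is needed. In \cite{ALW} this serves to approximate a
function on a given mesh. Here similar arguments help to produce the mesh. Aligned slices
give meshes for model configurations, and the edgewise estimate, applied
to a change of coordinates, shows that these meshes can be deformed to
fit the true faces, however thin their elements are.

The paper is arranged as follows. Section \ref{sec:tools} contains the
notation, the interpolation lemmas and some elementary meshes. In Section
\ref{sec:decomposition} we split space into four kinds of regions. They
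are meshed in Section \ref{sec:main}, which ends with the main result,
Theorem \ref{thm:main}. Section \ref{sec:applications} gives the
consequences for polyhedra and for finite element meshes. A planar lemma
is proved in the appendix.

We close with some remarks on earlier work; see also the survey
\cite{BE}. Bern, Mitchell and Ruppert \cite{BMR} constructed nonobtuse
triangulations of linear size for polygons. For planar straight line
graphs, Mitchell \cite{Mitchell} obtained $O(n^2\log n)$ triangles with
angles at most $7\pi/8$, Tan \cite{Tan} obtained $O(n^2)$ triangles with
angles at most $11\pi/15$, and Bishop \cite{Bishop} obtained
$O(n^{5/2})$ nonobtuse triangles. The closest result in higher
dimensions is due to Bern, Chew, Eppstein and Ruppert \cite{BCER}, who
gave nonobtuse triangulations of polynomial size for point sets, with no
prescribed edges or faces. Octree and Delaunay methods \cite{MV,CDS}
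treat polyhedra, but the size of their meshes depends on the geometry.
Nonobtuse meshes are known for special domains \cite{BKKS}. Chazelle
\cite{Chazelle} showed that some polyhedra need $cn^2$ tetrahedra even
without an angle condition.

We also use several classical ideas: the compression of empty scales
\cite{BEG}, the separation into thick and thin parts \cite{Bishop},
quantitative general position as in Thurston's jiggling lemma
\cite{Thurston}, the Lipschitz vector fields of Mostowski and
Parusi\'nski \cite{Mostowski,Parusinski}, and Whitehead's secant
approximation \cite{Whitehead}. The versions that we need are proved
below.

\section{\label{sec:tools}Notation, interpolation, elementary meshes}

We work in $\R^d$, $d\in\{2,3\}$, with the Euclidean norm $|\cdot|$ and
the maximum norm $\|\cdot\|$. Distances and balls are Euclidean. The
$x_3$-direction is called vertical. All triangulations are conforming. A
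triangulation \emph{respects} a hyperplane if every element lies in one
of the two closed half-spaces. It \emph{resolves} a convex polytope if
the polytope and each of its faces is a union of simplices. Segments and
points count as degenerate polygons. A quantity is \emph{polynomial} if
it is at most $CN^C$, where $N$ is the combinatorial size of the data.
The constants $c,C>0$ are absolute unless a dependence is stated.

For a $k$-simplex $T$ let $\theta(T)$ be the largest $k$-dimensional
volume spanned by the unit vectors of $k$ edges of $T$, compare
\cite{Jamet}. Independent edges form a spanning tree, so $\theta(T)$ is
$k!\,|T|$ divided by the smallest product of the edge lengths of a
spanning tree. For every vertex $z$ of $T$ and every $p\notin\aff T$,
\begin{equation}\label{eq:cone}
  \theta(\conv(T,p))\ge\theta(T)\,\frac{\dist(p,\aff T)}{|p-z|}.
\end{equation}
The \emph{quality} of a triangulation is $\min_T\theta(T)$. A
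triangulation is \emph{good} if its quality is at least $c$. We write
$I$ for piecewise linear nodal interpolation.

\begin{lemma}[stability, edge by edge]\label{lem:stab}
  For a $d$-simplex $T$ and a scalar or vector valued function $f$ on
  $T$ we have $\Lip(If)\le3\Lip(f)/\theta(T)$. If $d=3$, then
  $\cos(\alpha(T)/2)\ge\theta(T)/3$, and every face $F$ of $T$ satisfies
  $\theta(F)\ge\theta(T)/3$.
\end{lemma}

\begin{proof}
  The derivative of $If$ along an edge is a difference quotient of $f$.
  By Cramer's rule every unit vector is a combination of $d$ unit edge
  vectors with coefficients of modulus at most $1/\theta(T)$. This gives
  the first assertion.

  For a face angle $\alpha$ let $f$ be the distance to its vertex, and
  for a dihedral angle $\alpha$ let $f$ be the distance to the line
  through its edge. Then $If$ has derivative $1$ along both unit vectors
  $t,t'$ that enclose $\alpha$. Hence
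  $2\le|\nabla If|\,|t+t'|\le6\cos(\alpha/2)/\theta(T)$. Finally, the
  largest angle $\alpha$ of $F$ is at least $\pi/3$, so that
  $\theta(F)\ge\sin\alpha\ge\cos(\alpha/2)$.
\end{proof}

\begin{lemma}[moving a mesh]\label{lem:move}
  Let $\cT$ be a triangulation of quality $\theta$ of a convex polytope
  $D\subset\R^d$, and let $\Phi:D\to\R^d$ be bi-Lipschitz with constant
  $L$. Assume that on each element $\Phi$ differs from an affine map by
  a map with Lipschitz constant at most $\theta/(8L)$. Then $I\Phi$ maps
  $\cT$ onto a triangulation of quality at least $(2L)^{-6}\theta$.
  Moreover:
  \begin{enumerate}
  \item[(a)] If $\Phi$ maps an element into a closed half-space, so does
    $I\Phi$.
  \item[(b)] Let $P\subset\Phi(D)$ be a convex polytope such that the
    preimages of $P$ and of its faces are unions of simplices. Then
    $I\Phi(\Phi^{-1}P)=P$. The same identity holds for every compact
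    subset of $\Phi(D)$ whose boundary is a union of such polytopes.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By Lemma \ref{lem:stab}, $\Lip(\Phi-I\Phi)\le1/(2L)$ on each element,
  and hence on the convex set $D$. Thus the maps
  $\Phi_t=(1-t)\Phi+tI\Phi$, $0\le t\le1$, are bi-Lipschitz with
  constant $2L$. This gives the bound on the quality, and (a) is clear.

  In (b) the map $\Phi_t\circ\Phi^{-1}$ sends every face of $P$ into
  itself. It therefore has degree one on $P$ and maps $P$ onto $P$. If
  the boundary of a compact set $S$ consists of such polytopes, then the
  degree of $\Phi_t\circ\Phi^{-1}$ on $S$ at a point off $\partial S$ is
  independent of $t$. For an injective map the degree is non-zero exactly
  on the image. Hence the image is $S$.
\end{proof}

Next we separate the length scales of a finite set $V\subset\R^d$. Put
$r(x)=\dist(x,V)$. Let $K\ge1000$, and let $\cD\subset(0,\infty)$ be a
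non-empty finite set that contains $\|v-w\|$ for all distinct $v,w\in V$.
Consider consecutive elements $s<s'$ of $\cD\cup\{0,\infty\}$ with
$s'>K^3s$, and put $a=Ks$, $b=s'/K$. The relation $\|v-w\|\le s$ is then
an equivalence on $V$. For one point $v$ of each class we call
\[
  \{a\le\|x-v\|\le b\}\qquad\text{and}\qquad\{a/2\le\|x-v\|\le2b\}
\]
a \emph{ring} and an \emph{enlarged ring} with centre $v$. Every point of
$V$ is the centre of a ring with $a=0$, and there is one ring with
$b=\infty$. Let $A$ be the closure of the complement of all rings. It is
compact.

\begin{lemma}[rings]\label{lem:rings}
  \begin{enumerate}
  \item[(a)] The enlarged rings are pairwise disjoint, and on each of
    them $\frac12\|x-v\|\le r(x)\le2\|x-v\|$.
  \item[(b)] If a set $F$ meets an enlarged ring and
    $\dist(v,F)\in\cD\cup\{0\}$, then $\dist(v,F)\le a/K$.
  \item[(c)] For $x\in A$ there is $s\in\cD$ with
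    $K^{-4}s\le r(x)\le K^4s$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $r_\infty$ be the distance to $V$ in the maximum norm. Different
  classes are at least $Kb$ apart. Hence enlarged rings with the same $s$
  are disjoint, and $\|x-v\|-s\le r_\infty(x)\le\|x-v\|$ on each of them.
  Rings with a larger $s$ have inner radius at least $K^2b$, so
  $r_\infty$ takes different values there. This proves (a). In (b) we
  have $\dist(v,F)<s'$, hence $\dist(v,F)\le s$. For (c) let
  $s\le r_\infty(x)\le s'$ with consecutive $s,s'$. The case $s'\le K^3s$
  is clear. Otherwise $x$ is not interior to a ring, so that
  $0<r_\infty(x)\le a$ or $r_\infty(x)\ge b-s$.
\end{proof}

\begin{lemma}[covering in general position]\label{lem:cover}
  Let $G\subset A$ be compact, $0<\eta\le1$ and $h=\eta r/K$. Let unit
  \emph{reference vectors} be attached to every point of $G$: at most
  three if $d=2$, and two vectors $\nu,\tau$ with
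  $|\nu\cdot\tau|\le\frac12$ if $d=3$. Then there are at most
  $C(K)\eta^{-d}\,\#V\,\#\cD$ points $x_i\in G$ and simplices $\Delta_i$
  such that, with $h_i=h(x_i)$, the balls $B(x_i,h_i)$ cover $G$ and
  \[
    B(x_i,2h_i)\subset\Delta_i\subset B(x_i,7h_i).
  \]
  Let $\cN_i$ be the family of the unit facet normals of all $\Delta_j$
  with $|x_j-x_i|\le50h_i$. Any $d$ vectors from $\cN_i$ and from the
  reference vectors of $x_i$, at least one of them from $\cN_i$, have a
  determinant of modulus at least $c_0$. For $d=3$ we also have
  $|\mu\cdot\tau(x_i)|\ge c_0$ for $\mu\in\cN_i$. The constant $c_0>0$ is
  independent of $K$.
\end{lemma}

\begin{proof}
  Take a maximal family of disjoint balls $B(x_i,h_i/3)$. Since
  $\Lip h\le10^{-3}$, the balls $B(x_i,h_i)$ cover $G$, and each
  $B(x_i,200h_i)$ contains at most $C$ centres. The number of centres is
  bounded by Lemma \ref{lem:rings}(c) and a comparison of volumes.

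  We circumscribe $\Delta_i$ about $B(x_i,2h_i)$ and choose the normals
  one at a time from small fixed caps around the normals of a regular
  simplex. Each new normal $\mu$ is subjected to conditions
  $|\mu\cdot w|\ge c_1|w|$. For every $\cN_i$ that will contain $\mu$, we
  let $w$ run through one vector orthogonal to each earlier member or
  reference vector, and for $d=3$ also through the pairwise cross
  products of these vectors and through $\tau(x_i)$. There are at most
  $C$ conditions, and each excludes a set of measure $O(c_1)$. So they
  can be met for a small absolute $c_1$, and we may take $c_0=c_1^2$.
\end{proof}

The first elementary mesh accepts any good mesh on its boundary. It is
this property that stops the propagation of refinement.

\begin{lemma}[layered polytope]\label{lem:layers}
  Let $Z\subset\R^d$ be a convex polytope and $\nu$ a unit vector. Assume
  that any $d$ vectors among $\nu$ and the unit facet normals have a
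  determinant of modulus at least $c_2>0$. Let $Z$ be cut into
  \emph{layers} by hyperplanes whose unit normals are within $c_2/2$ of
  $\nu$ and whose \emph{sections} with $Z$ are pairwise disjoint. Then
  each layer or section $Y$ has a point $p_Y$ in its relative interior
  such that
  \begin{equation}\label{eq:layers}
    \diam Y\le C\dist(p_Y,\partial Z),\qquad
    |p_Y-p_S|\le C\dist(p_Y,\aff S),
  \end{equation}
  the latter whenever $S$ is a section bounding the layer $Y$. Every good
  triangulation of $\partial Z$ that respects the hyperplanes extends to
  a good triangulation of $Z$ of polynomial size that respects them. The
  constants depend on $c_2$.
\end{lemma}

\begin{proof}
  Let $B(z_0,\varrho)$ be a largest ball in $Z$. A convex combination of
  at most $d+1$ outer normals $\mu_j$ of touching facets vanishes. By the
  determinant condition exactly $d+1$ normals occur, with coefficients at
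  least $c_2/(d+1)$. The inequalities $\mu_j\cdot(y-z_0)\le\varrho$ for
  $y\in Z$ therefore give $\diam Z\le C\varrho$.

  Let $z_-$ and $z_+$ be the vertices at which $\nu\cdot x$ is smallest
  and largest. Every unit edge vector $t$ of $Z$ satisfies
  $|t\cdot\nu|\ge c_2$, and $Z$ lies in the cone spanned by the edges at
  $z_\pm$. Hence, for each unit vector $\nu'$ within $c_2/2$ of $\nu$,
  \begin{equation}\label{eq:tips}
    \pm\nu'\cdot(z_\pm-y)\ge\tfrac12c_2|z_\pm-y|\qquad\text{for all }y\in Z.
  \end{equation}
  Thus the polygonal path $z_-z_0z_+$ is uniformly transversal to all the
  hyperplanes. Let $p_S$ be its intersection with the section $S$, and
  let $p_Y$ be the midpoint, in arc length, of its part in the layer $Y$.
  The second inequality in \eqref{eq:layers} follows.

  Let $\lambda$ be the arc length from $p_Y$ to the nearer end of the
  path, say $z_-$. Convexity gives $\dist(p_Y,\partial Z)\ge c\lambda$.
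  The path leaves $Y$ within the distance $2\lambda$ from $z_-$, so
  \eqref{eq:tips} gives $Y\subset B(z_-,4\lambda/c_2)$. This proves the
  first inequality.

  To extend a triangulation, join $S\cap\partial Z$ to $p_S$ for each
  section, and then $\partial Y$ to $p_Y$ for each layer. The result is
  good by \eqref{eq:cone} and \eqref{eq:layers}.
\end{proof}

A planar \emph{subdivision} consists of simple polygons that meet edge
to edge; consecutive edges of a polygon may be collinear. We call it
\emph{centred} if every edge $e$ has an interior point $p_e$ and every
polygon $\sigma$ has a point $p_\sigma$, lying strictly on the inner side
of the line through each edge $e$ of $\sigma$, such that
\begin{equation}\label{eq:centred}
  |p_\sigma-p_e|\le C\dist(p_\sigma,\aff e).
\end{equation}
The triangles $\conv(z,p_e,p_\sigma)$, with $z$ an endpoint of $e$, form
the \emph{derived triangulation}. The sine of their angle at $p_e$ is at
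least $1/C$, so this triangulation is good.

\begin{lemma}[planar subdivision]\label{lem:planar}
  Consider finitely many lines in $\R^2$ and a convex polygon $Q$ bounded
  by some of them. Let $V$ be the set of crossing points. Let $\cD$
  consist of the non-zero numbers $\|v-w\|$, $v,w\in V$, and the non-zero
  distances between points of $V$ and the lines. Then $Q$ has a centred
  subdivision of polynomial size in which no polygon is crossed by one of
  the lines. Every edge lies on a given line or on a line
  \begin{equation}\label{eq:candidates}
    \{x:\mu\cdot(x-v)=\lambda s\},\qquad
    v\in V,\quad s\in\cD,\quad(\mu,\lambda)\in\Lambda,
  \end{equation}
  where $\Lambda$ is a finite set that does not depend on the data.
\end{lemma}

The proof is in the appendix. The next lemma shows that aligned slices
in the sense of \cite{AN,ALW} need no control of their thickness.

\begin{lemma}[aligned slices]\label{lem:slices}
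  Let $D=Q\times[-\delta,\delta]$ with a convex polygon $Q$. Let finitely
  many vertical planes be given, and finitely many convex polygons in
  $D$, each contained in a plane of slope at most $L$. Then $D$ has a
  triangulation of polynomial size and of quality at least $c/(1+L^2)$
  that respects the vertical planes and resolves the polygons.
\end{lemma}

\begin{proof}
  The planes of the polygons and the planes $x_3=\pm\delta$ are graphs of
  affine functions. Apply Lemma \ref{lem:planar} to the lines through the
  sides of $Q$ and through the projected edges of the polygons, two lines
  through each projected vertex, the projected vertical planes, and the
  projected intersections of any two graphs. Over each derived triangle
  with vertices $y_0=z$, $y_1=p_e$, $y_2=p_\sigma$ the graphs are
  ordered. Two consecutive graphs enclose a prism with lower vertices
  $y_i^-$ and upper vertices $y_i^+$. We split it into
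  \[
    y_0^-y_1^-y_2^-y_2^+,\qquad y_0^-y_1^-y_1^+y_2^+,\qquad
    y_0^-y_0^+y_1^+y_2^+
  \]
  and omit degenerate tetrahedra. On each vertical face the diagonal is
  $y_i^-y_j^+$ with $i<j$, so the mesh is conforming. Every tetrahedron
  has a vertical edge and two edges in the graphs that project onto
  $y_0y_1$ and $y_1y_2$. These three edges give the bound on the quality.
\end{proof}

A vector field is \emph{tangent} to a plane if it is parallel to the
plane at all points of the plane. A trajectory of a Lipschitz field with
this property either stays in the plane or misses it.

\begin{lemma}[nearly aligned slices]\label{lem:nearly}
  For every $L$ there is $\eps>0$ with the following property. Let $D$
  and the polygons be as in Lemma \ref{lem:slices}. Let finitely many
  planes be given, together with a field $X=(u,1)$ on the
  $2\eps\delta$-neighbourhood of $D$ that is tangent to them and satisfies
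  \[
    |u|\le\eps,\qquad\Lip u\le\eps/\delta.
  \]
  Put $D'=D$ if all lateral faces of $D$ lie in given planes, and
  $D'=\{x\in D:\dist(x,\partial D)>\eps\delta\}$ otherwise. If the
  polygons lie in $D'$, then there is a triangulation of polynomial size
  and of quality at least $c(L)$ that covers $D'$, respects the planes
  and resolves the polygons. In the first case it triangulates exactly
  $D$.
\end{lemma}

\begin{proof}
  Let $\Phi(\xi,s)$ be the point at height $s$ on the trajectory through
  $(\xi,0)$. Then $|\Phi-\mathrm{id}|\le\eps\delta$ and, by Gronwall's
  inequality, $\Lip(\Phi-\mathrm{id})\le C\eps$ on $D$. The preimage of a
  given plane is the intersection of $D$ with a vertical plane, and
  $\Phi$ preserves the two sides.

  Let $\cT_0$ be the mesh of Lemma \ref{lem:slices} for these vertical
  planes and no polygons, and let $\Psi$ be the interpolant of $\Phi$ on
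  $\cT_0$. By Lemmas \ref{lem:stab} and \ref{lem:move}, $\Psi$ satisfies
  the same two bounds as $\Phi$, with a larger $C$, and it preserves the
  closed sides of the planes. Its image contains $D'$. This follows from
  Lemma \ref{lem:move}(b) in the first case, and from Brouwer's theorem
  in the second.

  The preimage of a polygon under $\Psi$ consists of at most $\#\cT_0$
  convex polygons, which have slope at most $L+1$ if $\eps$ is small.
  Apply Lemma \ref{lem:slices} to these polygons and the vertical planes.
  The quality of the resulting mesh does not depend on $\eps$, so for
  small $\eps$ we can move it by $\Psi$ according to Lemma
  \ref{lem:move}. The image covers $D'$ for the same reasons as before.
\end{proof}

Long prisms accept arbitrary good meshes at their two ends.

\begin{lemma}[long prisms]\label{lem:prisms}
  For $a\le t\le b$ let $\cK_t$ be subdivisions in the planes $x_3=t$,
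  all of the same combinatorial type. Assume that the vertices depend
  affinely on $t$, that the edges keep their directions, and that each
  polygon sweeps out a prism of diameter at most $C(b-a)$. If
  $\cK_{(a+b)/2}$ is centred, then any good triangulations refining
  $\cK_a$ and $\cK_b$ extend to a good triangulation of polynomial size
  that refines the prisms and their faces.
\end{lemma}

\begin{proof}
  Divide the trajectories of the vertices at height $(a+b)/2$. An edge
  $e$ sweeps out a trapezoid, whose subdivided boundary we join to $p_e$.
  The point $p_\sigma$ lies strictly on the inner side of all face planes
  of its prism. Hence the prism is star-shaped with respect to
  $p_\sigma$, and we join its boundary to $p_\sigma$.

  The tetrahedra over the two ends are good by \eqref{eq:cone}. Every
  other tetrahedron has a horizontal edge parallel to some $e$, the
  horizontal edge $p_ep_\sigma$, and an edge of length at most $C(b-a)$
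  with vertical extent $(b-a)/2$. It is good by \eqref{eq:centred}.
\end{proof}

Let $\Gamma=\{0\le x_1\le x_2\le x_3\}$. The images of this cone under
the $48$ symmetries of the cube tile $\R^3$, and $\|x\|=x_3$ on $\Gamma$.

\begin{lemma}[frusta]\label{lem:frusta}
  Consider finitely many planes, among them the three that bound
  $\Gamma$. There is a set $E\subset\R$ of polynomial size with the
  following property. If $0<a\le b/2$ and $[a,b]\cap E=\emptyset$, then
  $\Gamma\cap\{a\le x_3\le b\}$ is swept out by subdivisions $\cK_t$ of
  polynomial size as in Lemma \ref{lem:prisms}, with a centred middle
  section, and no prism is crossed by a given plane.
\end{lemma}

\begin{proof}
  The non-horizontal planes cut $x_3=t$ in lines of fixed directions,
  whose offsets and crossing points are affine in $t$. Each element of
  the corresponding set $\cD$ is the value of one of polynomially many
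  affine functions of $t$. Hence the given lines and all lines
  \eqref{eq:candidates} are the sections of a fixed family of
  polynomially many planes. Let $E$ consist of the heights of the
  vertices and of the horizontal lines in the arrangement of this family,
  and of the heights of the given horizontal planes.

  For $t\in[a,b]$ the sections of the family form line arrangements of
  one combinatorial type. Apply Lemma \ref{lem:planar} at height
  $(a+b)/2$. The polygons, edges and vertices obtained are unions of
  faces of that arrangement, so they continue to all heights in $[a,b]$.
  The whole frustum has diameter at most $C(b-a)$.
\end{proof}

\section{\label{sec:decomposition}Decomposition of space}

From now on $\cH$ is a set of $n$ planes in $\R^3$ which contains the face
planes of a cube. Let $\cL$ be the union of their $m$ intersection lines.
These lines and the planes are called \emph{flats}. For each line $\ell$
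and each flat $F$ not parallel to $\ell$, take the point of $\ell$ nearest
to $F$, and let $V=V(\cH)$ be the set of all these points. Then
\begin{equation}\label{eq:angle1}
  r(x)\sin\angle(\ell,F)\le\dist(x,F)\qquad\text{for }x\in\ell.
\end{equation}
For two planes $H,H'\in\cH$ we have similarly
\begin{equation}\label{eq:angle2}
  \dist(x,\cL)\sin\angle(H,H')\le\dist(x,H')\qquad\text{for }x\in H.
\end{equation}
Let $P_F$ be the orthogonal projection onto the directions of $F$.

\begin{lemma}[tangent fields]\label{lem:fields}
  Let $Y$ be a Lipschitz field on $\R^3$ that vanishes on $V$ and
  satisfies $|Y-P_FY|\le\kappa$ on every flat $F$. Then there is a field
  $X$ tangent to all planes of $\cH$ with $|X-Y|\le3\kappa$ and
  $\Lip X\le16\Lip Y$.
\end{lemma}

\begin{proof}
  Put $Y_1=P_\ell Y$ on each line $\ell$. For $x\in\ell$ and
  $x'\in\ell'$, the bound $|Y(x)|\le r(x)\Lip Y$ and \eqref{eq:angle1}
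  give
  \[
    |P_\ell Y(x)-P_{\ell'}Y(x')|\le|Y(x)|\sin\angle(\ell,\ell')
    +|Y(x)-Y(x')|\le2|x-x'|\Lip Y.
  \]
  Extend $Y_1-Y$ to $\R^3$ by Kirszbraun's theorem and retract the values
  onto the ball of radius $\kappa$. Then $|Y_1-Y|\le\kappa$ and
  $\Lip Y_1\le4\Lip Y$.

  Now put $X=P_HY_1$ on each plane $H$. Let $x\in H$ and $x'\in H'$ with
  non-parallel planes, and let $y$ be the point of $H\cap H'$ nearest to
  $x$. Since $(P_H-P_{H'})Y_1(y)=0$, we get
  \[
    |(P_H-P_{H'})Y_1(x)|\le|x-y|\sin\angle(H,H')\Lip Y_1\le|x-x'|\Lip Y_1.
  \]
  Thus $\Lip X\le2\Lip Y_1$ and $|X-Y_1|\le2\kappa$ on the union of the
  planes. We extend $X-Y_1$ as before.
\end{proof}

The decomposition depends on a small absolute constant $\gamma$ and a
large absolute constant $K$. After them we choose parameters $\eta$ and
$\beta$ with polynomial reciprocals, and $\delta=c_3\beta$ with a small
absolute constant $c_3$.

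\paragraph{Cores.}
For $v\in V$ let $\cH_v$ consist of the images of $\cH$ under the $48$
symmetries of an axis-parallel cube centred at $v$, together with the
nine mirror planes. Let $E_v$ be the set of Lemma \ref{lem:frusta} for
$\cH_v$, with $v$ as origin. Let $\cD$ consist of the positive numbers
among the following, for all $v,w\in V$: the numbers $\|v-w\|$, the
distances from $v$ to the flats of $\cH_v$ and to the points of
$V(\cH_v)$, and the elements of $E_v$. This set has polynomial size. We
form the rings and the set $A$ for $V$ and $\cD$. The \emph{core} of a
ring is
\[
  \{(1+\gamma)a\le\|x-v\|\le(1-\gamma)b\}.
\]

\paragraph{Cells.}
Let $h=\eta r/K$ and $G=\{x\in A:\dist(x,\cL)\ge\eta r(x)\}$. For $x\in G$
we choose reference vectors. If a line passes within $2\eta r(x)$ of $x$,
then $\tau(x)$ is its direction. Otherwise, if $B(x,7h(x))$ meets a ring
with centre $v$, then $\tau(x)$ is the direction of $x-v$. If planes of
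$\cH$ meet $B(x,50h(x))$, then $\nu(x)$ is the normal of one of them. A
vector that is still undefined is chosen orthogonal to the other one. By
\eqref{eq:angle1} and Lemma \ref{lem:rings}(b) we have
$|\nu\cdot\tau|\le\frac12$. By \eqref{eq:angle2}, the planes that meet
$B(x,50h(x))$ are disjoint in this ball and have normals within $C/K$ of
$\nu(x)$.

Take the tetrahedra $\Delta_i$ of Lemma \ref{lem:cover}. Let $O$ be their
union and $U$ the closure of $\R^3\setminus O$. For small $\eta$ the set
$O$ misses the cores, and
\begin{equation}\label{eq:thin}
  \dist(x,\cL)\le\eta r(x)\qquad\text{for }x\in U\cap A.
\end{equation}
Cut $\Delta_i$ by the facet planes of all $\Delta_j$ with $j<i$ that meet
it, and discard the parts contained in these $\Delta_j$. The remaining
convex polytopes are the \emph{cells}. They tile $O$.

A two-dimensional intersection of two cells is an \emph{interface}. If we
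cut the facets of a cell in $\Delta_i$ by the facet planes of all
$\Delta_j$ that meet $\Delta_i$, then the resulting polygons on
$\partial O$ are called \emph{walls}. The interfaces and walls tile the
boundaries of the cells, and the walls tile $\partial U=\partial O$. The
planes that define a cell in $\Delta_i$, its interfaces and its walls all
have their normals in $\cN_i$.

A \emph{triple point} is an isolated intersection point of three planes,
each of which belongs to $\cH$ or carries a facet of some $\Delta_i$.
There are polynomially many.

\paragraph{Slabs.}
Outside the rings, $U$ consists of thin tubes around the lines. We cut
these into short parts. On each line $\ell$ choose a maximal family of
disjoint segments $J$ with midpoint $z$, length $\gamma r(z)$ and
$B(z,2\gamma r(z))\subset A$. By Lemma \ref{lem:rings}(c) the total number
of segments is polynomial, and it does not depend on $\eta$. In each $J$
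we choose successively a point $y$ such that
\begin{itemize}
\item $|y-y'|\ge100m\eta\,r(y)$ for all points $y'$ chosen earlier;
\item every triple point has distance at least $\beta r(y)$ from the plane
  through $y$ orthogonal to $\ell$.
\end{itemize}
The first condition excludes at most a quarter of $J$ if $1/\eta$ is a
sufficiently large polynomial. Then the same holds for the second
condition if $1/\beta$ is a sufficiently large polynomial. We also require
$m\eta\le\gamma/1000$ and $\beta\le\eta/K$.

Take coordinates with origin $y$, vertical axis $\ell$ and unit length
$r(y)$. By \eqref{eq:angle1} all lines that meet $B(0,40m\eta)$ are nearly
vertical. By \eqref{eq:thin}, the points of $U\cap B(0,30m\eta)$ with
$|x_3|\le\eta$ thus lie within $3\eta$ of at most $m$ points. Hence there
is $w\in[10m\eta,20m\eta]$ such that $U$ misses the frame
\begin{equation}\label{eq:frame}
  \{w-\eta\le\max(|x_1|,|x_2|)\le w,\ |x_3|\le\eta\}.
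\end{equation}
With $Q=[-w,w]^2$ we call $\Sigma=U\cap(Q\times[0,\delta])$ a \emph{slab}.
Its \emph{caps} are $Q\times\{0\}$ and $Q\times\{\delta\}$. Each cap is
divided into polynomially many \emph{grid squares} of side at most
$\delta$. The boxes $Q\times[0,\delta]$ are pairwise disjoint and lie in
$A$.

\paragraph{Pieces.}
Remove the cores and the slabs from $U$ and take the closure. Its
connected components are the \emph{pieces}.

\begin{lemma}[size of the pieces]\label{lem:size}
  A piece that meets no ring lies in $B(x,100\gamma r(x))$ for each of its
  points $x$. Any other piece lies in a shell
  $\{|\,\|x-v\|-t\,|\le C\gamma t\}$, where $v$ is the centre of a ring and
  $t\in\{a,b\}$, $0<t<\infty$. Here $C$ is independent of $\gamma$ and
  $K$.
\end{lemma}

\begin{proof}
  By Lemma \ref{lem:rings}(a) it suffices to show that a path which starts
  at $x$ and runs in the intersection of a piece with $A$ cannot leave
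  $B(x,100\gamma R)$, where $R=r(x)$. Suppose that it does, and stop it
  there.

  By \eqref{eq:thin} the path is covered by the $2\eta R$-neighbourhoods
  of the lines. If two of these neighbourhoods meet on the path, then by
  \eqref{eq:angle1} the two lines stay within $5\eta R$ of each other in
  $B(x,200\gamma R)$. Since the path is connected, it stays within
  $7m\eta R$ of one line $\ell$. Its projection onto $\ell$ is an interval
  of length at least $99\gamma R$.

  At most one boundary cube of a ring is near this interval. If there is
  one, then $\|\cdot-v\|$ changes along the interval at a rate of at least
  $\frac12$, by Lemma \ref{lem:rings}(b). So the points of the interval
  within $3\gamma R$ of a ring lie in a subinterval of length
  $16\gamma R$. By maximality, the rest contains one of the segments $J$
  well in its interior. The path must then pass through the slab of $J$,
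  which is impossible.
\end{proof}

\section{\label{sec:main}Construction of the mesh}

We triangulate the complement of the unbounded core. Four cases are
treated, in this order:
\begin{enumerate}
\item the pieces, which are meshed by nearly aligned slices and receive no
  boundary mesh;
\item the bounded cores, which accept the meshes of the adjacent pieces;
\item the slabs, which accept two unrelated meshes on their caps;
\item the cells, which accept whatever has been produced on the walls.
\end{enumerate}
No step changes the mesh of an earlier one. Therefore the quality is
reduced only a bounded number of times.

The \emph{data} of a piece are the walls that meet it, the triple points
on these walls, and the grid squares of the caps that meet it.

\begin{lemma}[piece away from the rings]\label{lem:tube}
  A piece that meets no ring is covered by a good triangulation of
  polynomial size that respects $\cH$ and resolves the data of the piece.
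\end{lemma}

\begin{proof}
  By \eqref{eq:thin} and Lemma \ref{lem:size}, the piece and its data lie
  in $B(x_0,C\gamma R)$, where $x_0$ is a point of a line $\ell$ and
  $R=r(x_0)$. Take $\ell$ as the vertical axis. Let $\chi$ be a cut-off
  function equal to $1$ on $B(x_0,\sqrt\gamma R)$ and supported in
  $B(x_0,2\sqrt\gamma R)$. By \eqref{eq:angle1}, Lemma \ref{lem:fields}
  applies to $Y=\chi e_3$ with $\kappa=2\sqrt\gamma$. Dividing by the third
  component, we get a tangent field $(u,1)$ on $B(x_0,\sqrt\gamma R)$ with
  \begin{equation}\label{eq:axial}
    |u|\le C\sqrt\gamma,\qquad\Lip u\le C/(\sqrt\gamma R).
  \end{equation}
  If a wall among the data belongs to $\Delta_i$, then $\tau(x_i)$ is the
  direction of a nearby line, and it is vertical up to $C\gamma$. So the
  wall has slope at most $2/c_0$. The caps are orthogonal to nearby lines
  and have small slope. For small $\gamma$, Lemma \ref{lem:nearly} applies
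  to a cube of side $C\gamma R$ around $x_0$.
\end{proof}

Consider a core with $0<a<b<\infty$ and take its centre $v$ as origin.
Since $[a,b]$ misses $E_v$, Lemma \ref{lem:frusta} divides its
intersection with $\Gamma$ into prisms. We fix these prisms and their
mirror images.

\begin{lemma}[pieces at a ring]\label{lem:shell}
  The pieces in one shell of Lemma \ref{lem:size} are covered by a good
  triangulation of polynomial size that respects $\cH$ and is invariant
  under the $48$ symmetries about $v$. It resolves the data of these
  pieces, the adjacent faces of the core, and the edges of the prisms on
  these faces, if there are any.
\end{lemma}

\begin{proof}
  We may assume $v=0$ and $t=1$. Let $\chi$ be a cut-off function equal to
  $1$ for $\frac23\le\|x\|\le\frac32$ and supported in
  $\frac12\le\|x\|\le2$. By Lemma \ref{lem:rings}(b) and the definition of
  $\cD$, the field $Y=\chi x$ vanishes on $V(\cH_v)$, and Lemma
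  \ref{lem:fields} applies to $\cH_v$ with $\kappa=1/K$. Let $X$ be the
  resulting field.

  The projective map $\Pi(x)=(x_1/x_3,\,x_2/x_3,\,1-1/x_3)$ sends rays from
  the origin to vertical lines, and it preserves planes and simplices.
  Near $\Gamma\cap\{x_3=1\}$ it is smooth and bi-Lipschitz, so it changes
  $\theta$ by a bounded factor. It maps
  $\Gamma\cap\{|1-1/x_3|\le C\gamma\}$ onto a triangular prism $D$ whose
  lateral faces lie in images of mirror planes. After normalization the
  image of $X$ is a field $(u,1)$ with $|u|\le C/K$ and $\Lip u\le C$.

  Take all polygons to be resolved, form their mirror images, and
  intersect these with $\Gamma$. They lie in planes that are uniformly
  transversal to the radial direction. For the faces of the core this is
  clear. For the walls and caps it holds because all lines near the shell,
  and hence the relevant vectors $\tau(x_i)$, are radial up to $C/K$. So the
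  images under $\Pi$ have slope at most $C/c_0$.

  For small $\gamma$ and large $K$, Lemma \ref{lem:nearly} triangulates
  $D$. We map the mesh back and reflect it. The $48$ copies fit together,
  since each reflection fixes its mirror pointwise.
\end{proof}

The boundary of a piece is contained in the resolved polygons. Hence every
piece is a union of elements, and we take these as its mesh.

\begin{lemma}[core]\label{lem:core}
  The meshes of the pieces extend into every bounded core. The extension
  is good, has polynomial size and respects $\cH$.
\end{lemma}

\begin{proof}
  The boundary mesh is good by Lemma \ref{lem:stab}. If $a=0$, then all
  planes that meet the core contain $v$, by Lemma \ref{lem:rings}(b). We
  join the boundary mesh to $v$ and use \eqref{eq:cone}. If $a>0$, we apply
  Lemma \ref{lem:prisms} in $\Gamma$ and reflect.
\end{proof}

\begin{lemma}[slab]\label{lem:slab}
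  The meshes of the pieces extend into every slab $\Sigma$. The extension
  is good, has polynomial size, respects $\cH$ and resolves the
  intersections of the walls with $\Sigma$.
\end{lemma}

\begin{proof}
  We use the coordinates of the slab and put $\rho=\sqrt{c_3}\,\beta$, so
  that $\delta=\sqrt{c_3}\,\rho$. We first construct a flow that preserves
  the walls as well as the planes.

  Let $x\in\Sigma$. Collect the planes of the walls that meet $B(x,3\rho)$,
  and for each edge of a wall that meets this ball collect the two facet
  planes that define it. Their normals belong to a single family $\cN_i$,
  and $\tau(x_i)$ is vertical up to $C\gamma$. If there were three such
  planes, or two of them and a plane of $\cH$ meeting the ball, then Lemma
  \ref{lem:cover} would give a triple point within $C\rho$ of $x$. For
  small $c_3$ this contradicts the choice of the slab. So we can define a
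  field $X_x$ on $B(x,3\rho)$ as follows.
  \begin{itemize}
  \item If there are two planes, with normals $\mu$ and $\mu'$, take
    $\mu\times\mu'$.
  \item If there is one plane, with normal $\mu$, take
    $\mu\times\tilde\nu$. Here $\tilde\nu$ equals the unit normal on each
    plane of $\cH$ and has values within $C/K$ of $\nu(x_i)$. By
    \eqref{eq:angle2} and Kirszbraun's theorem it can be chosen with
    $\Lip\tilde\nu\le C/\eta$.
  \item If there is no plane, take the field \eqref{eq:axial} with $x_0=y$.
  \end{itemize}
  By Lemma \ref{lem:cover} the third component has modulus at least
  $c_0/2$, and we divide by it. Then $|X_x|\le C$ and $\Lip X_x\le C/\rho$.
  In $B(x,3\rho)$ the field is tangent to $\cH$, to the walls and to their
  edges.

  Let $x$ run through a maximal $\rho$-separated subset of $\Sigma$. Take
  functions $\chi_x\ge0$ supported in $B(x,3\rho)$, with
  $\Lip\chi_x\le C/\rho$, whose sum is at most $1$ and equals $1$ near
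  $\Sigma$. The field $X=e_3+\sum\chi_x(X_x-e_3)$ satisfies the same bounds,
  has the same tangency near $\Sigma$, and equals $e_3$ over $\partial Q$
  by \eqref{eq:frame}.

  Let $\Phi(\xi,s)$ be the point at height $s$ on the trajectory through
  $(\xi,0)$. This is a bi-Lipschitz map of $Q\times[0,\delta]$ onto itself,
  with an absolute constant. On convex sets of diameter $C\delta$ it is
  affine up to a map with Lipschitz constant $C\delta/\rho=C\sqrt{c_3}$.
  The slab contains no vertex of a wall. So a wall meets it in a trapezoid
  whose lateral edges are trajectories, and this trapezoid is invariant.
  Consequently every component $\Sigma'$ of $\Sigma$ has the form
  $\Phi(W\times[0,\delta])$ with a connected set $W$, and in $\Sigma'$ the
  flow preserves the sides of all planes of $\cH$.

  Fix $\Sigma'$. Its bottom and its top each lie in one piece. The
  triangulations that cover these pieces induce good triangulations $\cM_0$
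  and $\cM_1$ of the two caps, with triangles of diameter at most $2\delta$.
  Move $\cM_1$ by $\Phi(\cdot,\delta)^{-1}$ according to Lemma
  \ref{lem:move}. This gives a good triangulation $\cM_1'$ of $Q$. Both
  $\cM_0$ and $\cM_1'$ resolve the bottom edges of the trapezoids of
  $\Sigma'$, and within $W$ they respect $\cH$. Lemma \ref{lem:planar},
  applied to the lines through all their edges, gives a good common
  refinement $\cM$.

  A good planar triangulation is a centred subdivision. Indeed, let $p_e$ be
  the midpoints of the edges. In a triangle $\sigma=z_1z_2z_3$ with shortest
  edge $z_2z_3$ put $p_\sigma=\frac12z_1+\frac14z_2+\frac14z_3$. The angles
  at $z_2$ and $z_3$ have sines of at least $\theta(\sigma)/2$, and
  \eqref{eq:centred} follows with the constant $2/\theta(\sigma)$.

  We can therefore apply Lemma \ref{lem:prisms} to the right prisms over
  $\cM_0$ for $0\le s\le\delta/2$ and to those over $\cM_1'$ for
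  $\delta/2\le s\le\delta$. We prescribe $\cM_0$, $\cM$ and $\cM_1'$ at the
  heights $0$, $\delta/2$ and $\delta$. The result is a good triangulation
  of $Q\times[0,\delta]$ with elements of diameter at most $C\delta$, and
  the bound on its quality does not depend on $c_3$. For small $c_3$ we move
  it by $\Phi$. The image has the traces $\cM_0$ and $\cM_1$ on the caps. By
  Lemma \ref{lem:move}(a) and (b), the elements over $W$ are mapped onto a
  triangulation of $\Sigma'$ with the required properties.
\end{proof}

\begin{lemma}[cells]\label{lem:cells}
  The mesh constructed so far extends to $O$. The extension is good, has
  polynomial size and respects $\cH$.
\end{lemma}

\begin{proof}
  The walls are already triangulated, and the triple points on them are
  nodes. Divide the edges of all interfaces at the triple points and at the
  existing nodes. An interface can meet a wall only in the boundary of both.
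  So this subdivision agrees with the existing mesh, and it respects $\cH$.

  Let $Z\subset\Delta_i$ be a cell. The planes of $\cH$ are disjoint in $Z$,
  and those that meet $Z$ have normals within $C/K$ of $\nu(x_i)$. For large
  $K$, Lemma \ref{lem:layers} thus applies to $Z$ with $c_2=c_0$. It also
  applies to each interface of $Z$. Indeed, if the interface has the normal
  $\mu$, then the projections of two unit vectors $\mu',\mu''$ onto its
  plane enclose an angle whose sine is at least $|\det(\mu,\mu',\mu'')|$. We
  extend the mesh first to the interfaces and then to the cells.
\end{proof}

\begin{theorem}[\textbf{arrangements of planes}]\label{thm:main}
  There are absolute constants $\theta_0>0$, $\alpha_0<\pi$ and $C$ such
  that, for any $n\ge1$ planes in $\R^3$ and any cube, the cube has a
  conforming triangulation with at most $Cn^C$ tetrahedra that respects all
  the planes and satisfies $\theta(T)\ge\theta_0$ and
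  $\alpha(T)\le\alpha_0$ for every element $T$.
\end{theorem}

\begin{proof}
  Add the face planes of the cube to obtain $\cH$. The requirements on
  $\gamma$, $K$ and $c_3$ made above involve absolute constants only. The
  numbers of cores, cells, slabs and pieces are polynomial in $n$. Lemmas
  \ref{lem:tube}--\ref{lem:cells} give a good triangulation of the
  complement of the unbounded core which respects $\cH$. Its size is a
  composition of a bounded number of polynomials. The triangulated region
  contains $\conv V$ and hence the given cube, which is a union of elements.
  The bound on the angles follows from Lemma \ref{lem:stab} with
  $\alpha_0=2\arccos(\theta_0/3)$.
\end{proof}

\begin{remark}
  We have not computed the constants. The proof gives a large exponent $C$
  and an angle $\alpha_0$ close to $\pi$, and it is not intended as a
  practical mesh generator. By \cite{Chazelle} the exponent is at least $2$.
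  We do not decide whether $\alpha_0=\pi/2$ can be achieved with polynomial
  size.
\end{remark}

\section{\label{sec:applications}Polyhedral domains and refinement of given
meshes}

If a triangulation respects a family of planes, then every intersection of
the corresponding closed half-spaces meets each element in a face of that
element, in the whole element, or not at all. This turns Theorem
\ref{thm:main} into a statement about prescribed faces.

\begin{corollary}[\textbf{polyhedra and polyhedral complexes}]
  \label{cor:polyhedra}
  Let a bounded polyhedron be given, together with finitely many polygons,
  segments and points in it, with total combinatorial size $n$. Then the
  polyhedron has a conforming tetrahedral mesh satisfying \eqref{eq:aim1}
  and \eqref{eq:aim2} in which its faces, edges and vertices and all the
  prescribed objects are unions of simplices.
\end{corollary}

\begin{proof}
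  Take the plane of each face or polygon, two planes through each edge or
  segment, and three independent planes through each vertex or point. Apply
  Theorem \ref{thm:main} in a cube that contains the polyhedron, and discard
  the elements outside the polyhedron.
\end{proof}

The polyhedron need not be convex or Lipschitz, and the prescribed objects
may intersect each other. In particular they may be the faces of one or
several finite element meshes.

\begin{corollary}[\textbf{refinement of arbitrary meshes}]
  Any tetrahedral meshes of a polyhedron $\Omega$ with $N$ elements in total
  have a common conforming refinement $\cT$ with at most $CN^C$ elements
  that satisfies \eqref{eq:aim1}. For all $T\in\cT$ and
  $u\in W^{2,\infty}(T)$,
  \[
    |u-Iu|_{W^{1,\infty}(T)}\le C\diam(T)\,|u|_{W^{2,\infty}(T)}.
  \]
  The constants depend neither on $\Omega$ nor on the given meshes.
\end{corollary}

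\begin{proof}
  Prescribe all faces of the meshes in Corollary \ref{cor:polyhedra}. For
  the estimate, subtract a linear Taylor polynomial from $u$ and apply Lemma
  \ref{lem:stab} with $\theta(T)\ge\theta_0$.
\end{proof}

\begin{appendix}
\section{Proof of the planar lemma}

\begin{proof}[Proof of Lemma \ref{lem:planar}]
  Form the rings and the set $A$ for $V$ and $\cD$. We use a large absolute
  constant $K$, which is fixed here independently of Section
  \ref{sec:decomposition}. We subdivide $A$ and the bounded rings. Their
  union contains $Q$, and at the end we discard the polygons outside $Q$.

  Consider a bounded ring with centre $v$. By Lemma \ref{lem:rings}(b), a
  given line that meets it crosses it in two segments, which are radial up
  to an angle $C/K$. These segments are pairwise disjoint, except at $v$ if
  $a=0$. Take $100$ fixed, equally spaced rays from $v$, and add those that
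  meet no segment at a point other than $v$. The ring is now divided into
  sectors, each contained in an angle of opening $2\pi/100+C/K$.

  On each of the two long sides $e,e'$ of a sector $\sigma$ choose the point
  with $\|x-v\|=b/2$ as $p_e$ and $p_{e'}$, and put
  $p_\sigma=\frac12(p_e+p_{e'})$. The sides of a square centred at $v$
  enclose angles of at least $\pi/4$ with the radii. Hence the chord
  $p_ep_{e'}$ is uniformly transversal to $e$ and $e'$, and
  \eqref{eq:centred} holds for these edges. All other edges of $\sigma$ lie
  on the two boundary squares. The point $p_\sigma$ lies on their inner side
  at a distance of at least $cb\ge c\diam\sigma$. So \eqref{eq:centred}
  holds for them however they are subdivided.

  To subdivide $A$ we apply Lemma \ref{lem:cover} with $G=A$ and $\eta=1$.
  The reference vectors are $e_1$, $e_2$ and $\nu(x)$, where $\nu(x)$ is the
  normal of a given line that meets $B(x,50h(x))$. If there is no such line,
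  we put $\nu(x)=(1,1)/\sqrt2$. The given lines do not cross in
  $B(x,r(x))$, so those that meet $B(x,50h(x))$ have normals within $C/K$ of
  $\nu(x)$.

  By Lemma \ref{lem:rings}(c), each $x_i$ has $v\in V$ and $s\in\cD$ with
  $|x_i-v|\le K^4s$ and $K^{-5}s\le h_i\le K^3s$. We can thus round the
  sides of $\Delta_i$ to lines \eqref{eq:candidates}, with a fixed finite set
  $\Lambda$, so that $B(x_i,h_i)\subset\Delta_i\subset B(x_i,8h_i)$ and the
  determinants remain at least $c_0/2$. We enlarge $\Lambda$ so that it also
  yields the sides of the squares and the $100$ rays.

  Cut $\Delta_i$ by the lines through the sides of all earlier triangles
  that meet it, and by the lines through those sides of boundary squares
  that meet it. The latter are at most two adjacent sides of one square.
  They are uniformly transversal to the given lines near $\Delta_i$, because
  these are nearly radial. Discard the parts that lie in a ring or in an
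  earlier triangle. The remaining convex polygons $Z$ tile $A$, and for large
  $K$ they satisfy the assumptions of Lemma \ref{lem:layers} with an
  absolute constant $c_2$.

  The subdivision consists of the sectors and of the layers of the polygons
  $Z$. Their sides are divided at all corners of adjacent polygons. This does
  not divide the long sides of the sectors or the sections of the polygons
  $Z$. For the layers and the sections we take the points of Lemma
  \ref{lem:layers}, and for all remaining edges we take the midpoints. Then
  \eqref{eq:centred} holds for the layers by \eqref{eq:layers}. The numbers
  of rings and triangles are polynomial, and so is the size of the
  subdivision.
\end{proof}
\end{appendix}

\end{document}
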